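\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[colorlinks=true,urlcolor=blue,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\def\le{\leqslant} \def\ge{\geqslant}
\def\P{{\mathbb P}} \def\Q{{\mathbb Q}} \def\R{{\mathbb R}}
\def\Z{{\mathbb Z}} \def\C{{\mathbb C}} \def\F{{\mathbb F}}
\def\x{{\mathbf x}} \def\y{{\mathbf y}} \def\z{{\mathbf z}} \def\u{{\mathbf u}}
\newcommand{\rank}{\operatorname{rank}}

\begin{document}
\title{The cubic form in 25 prime variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a nonsingular integral cubic form in $n\ge 25$ variables has a Zariski dense set of zeros whose coordinates are all prime up to sign, unless a congruence prevents this. The coordinates may be replaced by any finite number of affine-linear forms with pairwise independent linear parts. For nonsingular and sufficiently indefinite pairs of quadratic forms, $12$ variables are enough.
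\end{abstract}

\maketitle

\section{Introduction}

Let
\begin{align}\label{defF}
F(x_1,\ldots,x_n)=\sum_{1\le i\le j\le l\le n}c_{i,j,l}\,x_ix_jx_l
\end{align}
be a cubic form with integer coefficients, and let $H(\x)$ be its Hessian matrix. We call $F$ nonsingular if its gradient vanishes only at the origin of $\C^n$. Heath-Brown \cite{HB} showed that such a form has a nontrivial integer zero when $n\ge 10$, and Hooley \cite{Hooley} proved the Hasse principle for $n=9$.

Our subject is the corresponding question for primes. For a single quadratic form, primes need only a few more variables than integers do. After the work of Hua \cite{Hua} on diagonal forms in five variables and of Liu \cite{Liu} on generic forms in ten, Zhao \cite{Zhao} settled all regular forms in nine. Green \cite{Green} and Pei \cite{Pei} have since reached generic forms in eight and seven variables. For general cubic forms, and for systems of quadratic forms, the gap has been much wider. Cook and Magyar \cite{CM} gave the first general theorem, and Yamagishi \cite{Yam} reduced the number of variables for a single form. Liu and Zhao \cite{LZ} treated nonsingular systems of $R$ forms of degree $d$ under the condition $n\ge 4^{d+2}d^2R^5$. This means $n\ge 9216$ for one cubic form and $n\ge 32768$ for two quadratic forms.

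We shall prove a local to global principle for cubic forms in $25$ variables. It applies to arbitrarily many linear forms. Let
\begin{align}\label{defpsi}
\psi_j(\x)=\ell_j(\x)+b_j\qquad(1\le j\le k),
\end{align}
where $b_j\in\Z$ and the $\ell_j$ are nonzero integral linear forms, no two of them proportional. Given a system of integral forms, let $\widehat V$ be the affine cone of their common zeros. We say that $\x\in \widehat V(\Z)$ is a \emph{prime point} if $|\psi_1(\x)|,\ldots,|\psi_k(\x)|$ are all prime. Thus negative primes are allowed, as in the work of Bourgain, Gamburd and Sarnak \cite{BGS}. A prime point is \emph{positive} if every $\psi_j(\x)$ is positive. We say that there are \emph{no local obstructions} if, for each prime $p$, some $\x\in\widehat V(\Z_p)$ has $\psi_1(\x)\cdots\psi_k(\x)\in\Z_p^\times$.

\begin{theorem}\label{theorem1}
Let $F$ be a nonsingular cubic form as in \eqref{defF} with $n\ge 25$. Let $k\ge1$ be arbitrary, and let $\psi_1,\ldots,\psi_k$ be as in \eqref{defpsi}.
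\begin{enumerate}
\item[(i)] The prime points are Zariski dense in the cone $F=0$ if and only if there are no local obstructions.
\item[(ii)] The same holds for the positive prime points, provided that $F$ has a real zero $\x$ at which every $\ell_j(\x)$ is positive and $H(\x)$ has at least $11$ eigenvalues of each sign.
\end{enumerate}
\end{theorem}

Part (i) is the analogue, for cubic cones and products of linear forms, of the conjecture made in \cite{BGS} for orbits of groups. The choice $\psi_j(\x)=x_j$ gives the following.

\begin{corollary}\label{cor1}
Let $F$ be a nonsingular integral cubic form in $n\ge25$ variables which has a zero in $(\Z_p^\times)^n$ for every prime $p$. Then the zeros of the shape $(\pm p_1,\ldots,\pm p_n)$, with $p_1,\ldots,p_n$ prime, are Zariski dense in the cone $F=0$.
\end{corollary}

The argument also applies to quadratic forms. A system of forms over a field is called nonsingular if their gradients are linearly independent at every nonzero common zero over the algebraic closure.

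\begin{theorem}\label{theorem2}
Let $V\subset\P^{n-1}$ be defined by a nonsingular system of $R\ge2$ integral quadratic forms, where $n\ge 12$ if $R=2$, and $n\ge 2(R+1)^2$ if $R\ge3$. Suppose that every point of some nonempty open set $\Omega\subset V(\R)$ lies on a real line contained in $V$. Then, for any $\psi_1,\ldots,\psi_k$ as in \eqref{defpsi}, the prime points are Zariski dense in $\widehat V$ if and only if there are no local obstructions. The same holds for the positive prime points if $\Omega$ contains the class of a vector at which every $\ell_j$ is positive.
\end{theorem}

\begin{corollary}\label{cor2}
Let $F_1,F_2$ be a nonsingular pair of integral quadratic forms in $n\ge12$ variables, all of whose nontrivial real linear combinations have at least three eigenvalues of each sign. Suppose that $F_1,F_2$ have a common zero in $(0,\infty)^n$, and in $(\Z_p^\times)^n$ for every $p$. Then their common zeros in positive primes are Zariski dense in the cone $F_1=F_2=0$.
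\end{corollary}

We do not estimate exponential sums over primes. Instead we find a rational line on the variety, and apply the theorem of Green, Tao and Ziegler \cite{GT1,GT2,GTZ} on it. The idea of looking for primes on a linear subspace is due to Br\"udern, Dietmann, Liu and Wooley \cite{BDLW}. They obtained solutions of equations of odd degree in fixed multiples of primes. To remove the multipliers we need a line with no local obstruction at any prime, and this is an infinite set of conditions. We first use Ekedahl's sieve \cite{Ek} to choose a base point that avoids a small exceptional locus modulo every large prime. Only finitely many conditions on the direction of the line then remain.

In the cubic case the direction must satisfy a quadratic and a cubic equation. As in Wooley \cite{Wooley} and Browning, Dietmann and Heath-Brown \cite{BDH}, we restrict the cubic form to a subspace on which the quadratic form vanishes. We then use a theorem of Browning and Heath-Brown \cite{BH} on cubic polynomials in ten variables. For comparison, Brandes and Dietmann \cite{BD} found a rational line on every smooth cubic hypersurface with $n\ge31$, with no local requirements.

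Our results fall short of those given by the circle method in three respects. We prove no asymptotic formula, we treat only homogeneous equations, and for positive primes we need a real hypothesis that is presumably unnecessary.

\section{Notations}

We handle both theorems together, and write $F_1,\ldots,F_R$ for the forms and $d$ for their degree. In the \emph{cubic case} we have $d=3$, $R=1$, $F_1=F$ and $n\ge25$, and we put $m=17$. In the \emph{quadratic case} we have $d=2$, and we put $m=9$ if $R=2$ and $m=2R^2+3R+1$ if $R\ge3$. The hypothesis of Theorem \ref{theorem2} then reads $n\ge m+R+1$.

Let $V\subset\P^{n-1}$ be the scheme over $\Z$ defined by the forms. Over $\Q$ it is smooth and geometrically irreducible, and it lies in no hyperplane. We use the same letter for a nonzero vector and for the projective point it represents. A point of $V(\Q)$ is reduced modulo $p$ by means of a primitive integer vector.

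Let $K$ be a field, of characteristic other than $2$ and $3$, over which the system is nonsingular. For $\x\in V(K)$ we put
\begin{align*}
T_\x=\{\y\in K^n:\ \nabla F_r(\x)\cdot\y=0\ \text{ for }1\le r\le R\},
\end{align*}
and we choose a complement $U_\x$ of $K\x$ in $T_\x$. Then $\dim U_\x=n-R-1$. In the cubic case, let $q_\x(\y)=\frac12\y^TH(\x)\y$. Taylor's formula gives
\begin{align}\label{taylor}
F(u\x+\y)=u\,q_\x(\y)+F(\y)\qquad(\y\in U_\x).
\end{align}
Since $H(\x)\x=2\nabla F(\x)\ne\mathbf 0$, the vector $\x$ is isotropic for $q_\x$, it is not in the radical, and its orthogonal complement is $T_\x$. Hence
\begin{align}\label{split}
q_\x\ \cong\ (q_\x|_{U_\x})\perp(\text{a hyperbolic plane}).
\end{align}

We define $Y_\x\subset\P(U_\x)$ by $q_\x=F=0$ in the cubic case, and by $F_1=\cdots=F_R=0$ in the quadratic case. Its points $\y$ correspond to the lines $\langle\x,\y\rangle$ on $V$ through $\x$. Its expected dimension is $\delta=n-2-Rd$.

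The \emph{exceptional locus} $\Sigma$ is the closed subset of $V$, over $\Z$, consisting of those $\x$ for which $\nabla F_1(\x),\ldots,\nabla F_R(\x),\ell_j$ are linearly dependent for some $j$. In the cubic case we also include the points with $\rank H(\x)\le7$.

A point or a line of $\P^{n-1}(\Q_p)$ is \emph{admissible} if the corresponding subspace of $\Q_p^n$ contains a vector $\z\in\Z_p^n$ with $\psi_1(\z)\cdots\psi_k(\z)\in\Z_p^\times$. This is an open condition. If there are no local obstructions, then $V(\Q_p)$ has an admissible point for every $p$. (Should the given local solution be $\mathbf 0$, every point is admissible, and $V(\Q_p)\ne\emptyset$ by Lemma \ref{lemma31} below.)

The letter $v$ denotes a prime or $\infty$, with $\Q_\infty=\R$. We often use the fact that a nonempty open set of $\Q_v$-points on a smooth, geometrically irreducible variety is Zariski dense.

\section{Local and global solubility}

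This section collects the arithmetic results that we quote.

\begin{lemma}\label{lemma31}
Over $\Q_p$, each of the following has a nontrivial zero: a cubic form in at least $10$ variables; two quadratic forms in at least $9$ variables; $R$ quadratic forms in more than $2R^2+2R$ variables.
\end{lemma}

These are theorems of Demyanov and Lewis (see \cite{Lewis}), of Demyanov (see \cite{BLM}), and of Leep \cite{Leep}, respectively.

\begin{lemma}\label{lemma32}
Let $Z$ be the projective variety of a nonsingular system of $R$ rational forms of degree $d$ in at least $m$ variables. Let $S$ be a finite set of primes, and let $\Omega_v\subset Z(\Q_v)$ be nonempty and open for $v\in S\cup\{\infty\}$. Then some point of $Z(\Q)$ lies in every $\Omega_v$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma31} and the hypothesis, $Z$ has points over every $\Q_v$. So we need only the Hasse principle and weak approximation. For two quadratic forms in at least $9$ variables, these are due to Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{CSS}. In general, by Skinner's form \cite{Skinner} of Birch's theorem \cite{Birch}, they hold in $N$ variables when
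\begin{align*}
N-\sigma>R(R+1)(d-1)2^{d-1}.
\end{align*}
Here $\sigma$ is the dimension of the affine cone on which the gradients are dependent. For a nonsingular cubic form, $\sigma=0$. In the quadratic case this cone meets the zero set of the $R$ forms only at the origin, so $\sigma\le R$.
\end{proof}

\begin{lemma}\label{lemma33}
Let $Z\subset\P^9$ be defined by a nonsingular rational cubic form $G$. Let $S$ be a finite nonempty set of primes, and let $\Omega_p\subset Z(\Q_p)$ be nonempty and open for $p\in S$. Then some point of $Z(\Q)$ lies in every $\Omega_p$.
\end{lemma}

\begin{proof}
We use the following case of the main theorem of \cite{BH}. An integral cubic polynomial in at least $10$ variables has an integer zero if its cubic part is nonsingular and it has a nonsingular zero over $\Z_p$ for every $p$.

We may suppose that $G$ is integral. For $p\in S$, choose a primitive vector $\z_p\in\Z_p^{10}$ representing a point of $\Omega_p$. Let $s$ be large, put $D=\prod_{p\in S}p^s$, and choose $\mathbf a\in\Z^{10}$ congruent to $\z_p$ modulo $p^s$ for each $p\in S$.

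The polynomial $G(\mathbf a+D\u)$ has cubic part $D^3G(\u)$. For $p\in S$ it has the nonsingular zero $(\z_p-\mathbf a)/D$. For $p\notin S$ the map $\u\mapsto\mathbf a+D\u$ permutes $\Z_p^{10}$, so Lemma \ref{lemma31} supplies a nonsingular zero. Hence there is an integer zero $\u$. When $s$ is large enough, $\mathbf a+D\u$ is nonzero and lies in every $\Omega_p$.
\end{proof}

\begin{lemma}\label{lemma34}
Let $g_1,g_2\in\Z[z_1,\ldots,z_N]$ be coprime over $\Q$. Then there is a number $p_0$ with the following property. Let $S$ be a finite set of primes containing all $p\le p_0$. Let $\Omega_p\subset\Z_p^N$ be nonempty and open for $p\in S$, and let $\Omega_\infty\subset\R^N$ be a nonempty open cone. Then there is a vector $\z\in\Z^N$, lying in all of these sets, such that no prime outside $S$ divides both $g_1(\z)$ and $g_2(\z)$.
\end{lemma}

\begin{proof}
Shrink the given sets so that their boundaries have measure zero. By Ekedahl's sieve, in the form of \cite[Lemmas 20 and 21]{PS}, the vectors $\z$ in question have a density equal to the product of the local densities. For large $p$ the local density is positive and equal to $1-O(p^{-2})$. So the product is positive.
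\end{proof}

\begin{lemma}\label{lemma35}
Let $E\subset\Q^n$ be a subspace of dimension $2$ such that the line $\P(E)$ is admissible at every prime. Suppose that the restrictions of the $\ell_j$ to $E$ are nonzero and pairwise non-proportional. Then the vectors $\z\in E\cap\Z^n$ for which every $|\psi_j(\z)|$ is prime are Zariski dense in $E$. If all the $\ell_j$ are positive at some vector of $E$, one may also require every $\psi_j(\z)$ to be positive.
\end{lemma}

\begin{proof}
After changing the signs of some $\psi_j$, we may assume that all the $\ell_j$ are positive at some vector of $E$. On the lattice $E\cap\Z^n\cong\Z^2$, the $\psi_j$ form a system of finite complexity in the sense of \cite{GT1}. This lattice is dense in $(E\otimes\Q_p)\cap\Z_p^n$, so admissibility makes every local factor of the system positive.

The main theorem of \cite{GT1}, which is unconditional by \cite{GT2,GTZ}, now gives $\gg X^2(\log X)^{-k}$ lattice points of size at most $X$ at which every $\psi_j$ is a positive prime. A curve contains only $O(X)$ such lattice points.
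\end{proof}

\section{Lines through a point}

In the first two lemmas, $K$ is a field as in Section 2.

\begin{lemma}\label{lemma41}
\begin{enumerate}
\item[(i)] A nonzero linear form $\ell$ vanishes on $T_\x$ for only finitely many $\x\in V(\overline K)$.
\item[(ii)] In the cubic case, the affine variety $\{\x:\rank H(\x)\le r\}$ has dimension at most $r$.
\end{enumerate}
In particular, over $\Q$ one has $\dim\Sigma\le n-m-2$.
\end{lemma}

\begin{proof}
Both parts are standard, but the proofs are short. If (i) fails, then $\ell$ vanishes on $T_\x$ for all $\x$ on some irreducible projective curve $C\subset V$. For these $\x$ we have $\ell=\sum_r\lambda_r(\x)\nabla F_r(\x)$. The gradients are independent, so the $\lambda_r$ are regular functions on the punctured cone over $C$. They are homogeneous of degree $1-d<0$. Thus they are sections of a line bundle of negative degree on $C$, and they vanish. This contradicts $\ell\ne0$.

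For (ii), the cone $\{(\x,\y):H(\x)\y=\mathbf 0\}\subset\overline K^{2n}$ meets the diagonal only at the origin, because $H(\x)\x=2\nabla F(\x)$. Its dimension is therefore at most $n$. Above each $\x$ with $\rank H(\x)\le r$ it has a fibre of dimension at least $n-r$, and (ii) follows.

Consequently $\Sigma$ is finite in the quadratic case, and has dimension at most $6\le n-19$ in the cubic case.
\end{proof}

\begin{lemma}\label{lemma42}
Let $\x\in V(K)$, and in the cubic case suppose that $\rank H(\x)\ge8$. Then $Y_\x$ is geometrically integral of dimension $\delta$, and it lies in no hyperplane of $\P(U_\x)$. Moreover, the set $Y_\x'$ of its points at which the gradients of its defining forms are dependent has dimension at most $\delta-2$.
\end{lemma}

\begin{proof}
We work over $\overline K$, and first show that the last assertion implies the others. It shows that $Y_\x$ is a complete intersection of dimension $\delta>0$ which is regular in codimension one. Such a scheme is connected, and it is normal by Serre's criterion, so it is integral. Its homogeneous ideal is generated by the defining forms, and so contains no linear form.

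Consider the cubic case, with all gradients taken on $U_\x$. By \eqref{split}, the form $q_\x|_{U_\x}$ has rank at least $6$. So the points with $\nabla q_\x(\y)=\mathbf 0$ form a linear space of projective dimension at most $n-9=\delta-4$. At any other $\y\in Y_\x'$ we have $q_\x(\y)=F(\y)=0$ and $\nabla F(\y)=-u\nabla q_\x(\y)$ for some $u$. By \eqref{taylor}, the restriction of $F$ to $T_\x$ is singular at $u\x+\y$. This means that $T_{u\x+\y}=T_\x$, and Lemma \ref{lemma41}(i) leaves only finitely many such points $\y$.

Now consider the quadratic case. The radical of a nontrivial linear combination of $F_1,\ldots,F_R$ has dimension at most $R-1$. For otherwise $R-1$ forms completing it to a basis of the system would have a nontrivial common zero in the radical, and the system would be singular there. The combination therefore has rank at least $(n-R+1)-2R$ on $T_\x$, and hence on $U_\x$. So its radical in $U_\x$ has dimension at most $2R-2$. As $Y'_\x$ lies in the union of these radicals,
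\begin{align*}
\dim Y_\x'\le(R-1)+(2R-3)\le\delta-2,
\end{align*}
where we used $n\ge5R$.
\end{proof}

\begin{lemma}\label{lemma43}
There is a nonempty Zariski open subset $V^\circ$ of $V$, defined over $\Q$, such that every $\x\in V^\circ$ has the following properties.
\begin{enumerate}
\item[(i)] The system defining $Y_\x$ is nonsingular.
\item[(ii)] No $\ell_j(\x)$ is zero, and for $i\ne j$ the form $\ell_i(\x)\ell_j-\ell_j(\x)\ell_i$ is not identically zero on $U_\x$.
\item[(iii)] In the cubic case, $\det H(\x)\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In characteristic zero, every line $L$ through a general point of a smooth projective variety is free \cite[II.3.10--3.11]{Kollar}. Its normal bundle $\mathcal N$ in $V$ then satisfies $H^1(L,\mathcal N(-1))=0$. Hence the second map in
\begin{align*}
0\longrightarrow\mathcal N(-1)\longrightarrow\mathcal O_L^{\,n-2}\longrightarrow\mathcal O_L(d-1)^R\longrightarrow0
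\end{align*}
is surjective on global sections. For $L=\langle\x,\y\rangle$, this says that the coefficients of $w,\ldots,w^d$ in the polynomials $F_r(\x+w\y)$ have independent gradients with respect to $\y$. That is (i).

The function $\ell_j/\ell_i$ is not constant on $V$, so its differential is nonzero at a general point. This gives (ii).

In the cubic case, Lemma \ref{lemma41}(i) shows that the Gauss map $\x\mapsto\nabla F(\x)$ has finite fibres on $V$. Its differential is therefore injective at a general point. The kernel of this differential is the radical of $q_\x|_{U_\x}$, so (iii) follows from \eqref{split}.
\end{proof}

The next lemma explains the role of $\Sigma$. It is essential that $p_1$ does not depend on $\x$.

\begin{lemma}\label{lemma44}
There is a number $p_1$, depending only on the $F_r$ and the $\psi_j$, such that the following holds for all $p>p_1$ and all primitive $\x\in\widehat V(\Z)$.
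\begin{enumerate}
\item[(i)] If $p\nmid\ell_1(\x)\cdots\ell_k(\x)$, then $\x$ is admissible at $p$.
\item[(ii)] If the reduction of $\x$ modulo $p$ is not in $\Sigma$, then $\x$ lies on an admissible line over $\Q_p$ contained in $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $p_1\ge\max\{3,k\}$ so large that the system is nonsingular over $\F_p$ for $p>p_1$. Suppose that $\z\in\Z_p^n$ and that every $\ell_j(\z)$ is a unit. Then each $\psi_j(u\z)$ is divisible by $p$ for just one residue class of $u$. As $p>k$, the point $\z$ is admissible. This proves (i).

For (ii), write $\overline\x$ for the reduction, and let $J$ be the set of $j$ with $\ell_j(\overline\x)=0$. Since $\overline\x\notin\Sigma$, each $\ell_j$ with $j\in J$ is nonzero on $U_{\overline\x}$. By Lemma \ref{lemma42} and the Lang--Weil estimate \cite{LW}, the variety $Y_{\overline\x}$ has $p^\delta+O(p^{\delta-1/2})$ points over $\F_p$.

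Again by Lemma \ref{lemma42}, neither the forms $\ell_j$ with $j\in J$ nor a suitable maximal minor of the Jacobian matrix vanish identically on $Y_{\overline\x}$. Together they vanish at $O(p^{\delta-1})$ of its points. All implied constants depend only on $n$, $R$ and $k$. So, after enlarging $p_1$, we can find $\overline\y\in Y_{\overline\x}(\F_p)\setminus Y'_{\overline\x}$ with $\ell_j(\overline\y)\ne0$ for all $j\in J$.

The coefficients of $w,\ldots,w^d$ in the $F_r(\x+w\y)$ are $Rd$ integral polynomials in $\y$. They vanish at $\overline\y$, and their gradients there are independent. By Hensel's lemma, $\overline\y$ lifts to a vector $\y\in\Z_p^n$ with $\langle\x,\y\rangle\subset V$. Each $\ell_j(\x+w\y)$ is a nonzero polynomial in $w$ modulo $p$, of degree at most one. Hence they are all units for some $w\in\Z$, and then $\x+w\y$ is admissible.
\end{proof}

\section{The choice of the base point}

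\begin{proposition}\label{proposition51}
Suppose that there are no local obstructions, and let $\Omega_\infty\subset V(\R)$ be nonempty and open. Then there is a point $\x\in V(\Q)\cap\Omega_\infty$ which, for every prime $p$, lies on an admissible line over $\Q_p$ contained in $V$ or is itself admissible.
\end{proposition}

We look for $\x$ in a linear section that misses $\Sigma$ modulo every large prime. Let $\widehat\Sigma$ be the affine cone over $\Sigma$, including the origin. Call an $n\times m$ matrix $M$ over a field $K$ \emph{exceptional} if $M\u\in\widehat\Sigma$ for some nonzero $\u\in\overline K^m$.

\begin{lemma}\label{lemma51}
There are integral polynomials $g_1,g_2$ in the entries of $M$, coprime over $\Q$, which vanish at every exceptional matrix over every field.
\end{lemma}

\begin{proof}
The pairs $(M,\u)$ with $M\u\in\widehat\Sigma$ form a closed subset of $\mathbb A^{nm}\times\P^{m-1}$ over $\Z$. Its projection $\mathcal E$ to $\mathbb A^{nm}$ is therefore closed.

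Over $\Q$ we have $\dim\widehat\Sigma\le n-m-1$, by Lemma \ref{lemma41}. For each fixed $\u$, the condition $M\u\in\widehat\Sigma$ thus has codimension at least $m+1$. It follows that $\mathcal E$ has codimension at least $(m+1)-(m-1)=2$ over $\Q$. So its ideal contains two polynomials that are coprime over $\Q$.
\end{proof}

\begin{lemma}\label{lemma52}
Let $\Omega_v\subset V(\Q_v)$ be nonempty and open. Let $\mathcal M_v$ be the set of $n\times m$ matrices $M$ of rank $m$ over $\Q_v$ such that the system $F_r(M\u)$, $1\le r\le R$, is nonsingular and has a zero $\u$ with $M\u\in\Omega_v$. Then $\mathcal M_v$ is nonempty, open, and stable under nonzero scalars.
\end{lemma}

\begin{proof}
Stability under scalars is clear, and openness follows from the implicit function theorem. Choose a matrix of rank $m$ whose image passes through a point of $\Omega_v$ and is transverse to $V$ there. The images of all nearby matrices meet $\Omega_v$, again by the implicit function theorem. By Bertini's theorem, some of these matrices give a nonsingular system.
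\end{proof}

\noindent\textit{Proof of Proposition \ref{proposition51}}. Let $p_0$ be given by Lemma \ref{lemma34} for the polynomials of Lemma \ref{lemma51}, and let $S$ be the set of primes up to $\max\{p_0,p_1\}$. For $p\in S$, let $\Omega_p$ be the set of admissible points of $V(\Q_p)$.

By Lemmas \ref{lemma34}, \ref{lemma51} and \ref{lemma52}, there is an integer matrix $M$ which lies in $\mathcal M_v$ for all $v\in S\cup\{\infty\}$ and is not exceptional modulo any $p\notin S$. Apply Lemma \ref{lemma32} to the forms $F_r(M\u)$. We obtain a primitive $\u\in\Z^m$ such that the point $\x=M\u$ lies in $\Omega_v$ for all $v\in S\cup\{\infty\}$. In particular, $\x$ is admissible at each $p\in S$.

For $p\notin S$, the reduction of the vector $M\u$ is not in $\widehat\Sigma$. So it is nonzero, and the reduction of the point $\x$ is not in $\Sigma$. Lemma \ref{lemma44}(ii) now provides the required line. \qed

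\section{Rational lines on cubic hypersurfaces}

In this section we are in the cubic case. We call $\x\in V(\R)$ \emph{balanced} if $H(\x)$ has at least $11$ eigenvalues of each sign. This is an open condition.

\begin{proposition}\label{proposition61}
Let $\x\in V^\circ(\Q)$ be balanced. Then $Y_\x(\Q_p)\ne\emptyset$ for every $p$. Moreover, let $S$ be a finite nonempty set of primes, and let $\Omega_p\subset Y_\x(\Q_p)$ be nonempty and open for $p\in S$. Then some point of $Y_\x(\Q)$ lies in every $\Omega_p$.
\end{proposition}

Before proving this we check that balanced points exist. The argument imitates the one used by Mordell \cite{Mordell} for pencils of quadratic forms.

\begin{lemma}\label{lemma61}
The set $V(\R)$ contains a balanced point.
\end{lemma}

\begin{proof}
The nonzero real zeros of $F$ form a manifold of dimension $n-1$. A smooth real plane section of $V$ has odd degree, so one of its components is not contractible in $\P^2(\R)$. This component lifts to a path of zeros joining a vector to its negative. Hence some connected component of the manifold is stable under $\x\mapsto-\x$.

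Remove from this component the points with $\rank H(\x)\le n-3$. By Lemma \ref{lemma41}(ii), they form a closed semialgebraic set of codimension at least $2$. What remains is a nonempty connected set $\mathcal C$ with $\mathcal C=-\mathcal C$.

Let $\lambda_1(\x)\le\cdots\le\lambda_n(\x)$ be the eigenvalues of $H(\x)$. Since $H(-\x)=-H(\x)$, the continuous function $\lambda_{13}+\lambda_{n-12}$ is odd, and so it vanishes at some point of $\mathcal C$. There we have $\lambda_{13}\le0\le\lambda_{n-12}$, because $13\le n-12$. At most two eigenvalues are zero, and therefore $\lambda_{11}<0<\lambda_{n-10}$.
\end{proof}

For the rest of the section we fix $\x$ as in Proposition \ref{proposition61}, and write $q$ for $q_\x|_{U_\x}$. This form is nondegenerate, by \eqref{split} and Lemma \ref{lemma43}(iii). Let $G=\mathrm{SO}(q)$.

\begin{lemma}\label{lemma62}
The form $q$ vanishes on a rational subspace $\Pi\subset U_\x$ of dimension $10$. For all $g$ in a nonempty Zariski open subset $G^\circ$ of $G$, the restriction of $F$ to $g\Pi$ is nonsingular.
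\end{lemma}

\begin{proof}
The form $q$ has $n-2\ge23$ variables, and by \eqref{split} it has at least $10$ eigenvalues of each sign. After splitting off at most nine hyperbolic planes over $\Q$, we are left with an indefinite form in at least five variables. By Meyer's theorem it splits off one more. This gives $\Pi$.

Over $\C$, the connected group $G$ acts transitively on the projective quadric $q=0$. Both $\P(\Pi)$ and the divisor $Y_\x$ are smooth subvarieties of this quadric, the latter by Lemma \ref{lemma43}(i). By Kleiman's theorem \cite{Kleiman}, $\P(g\Pi)$ meets $Y_\x$ transversally for general $g$. Their intersection is the hypersurface of $\P(g\Pi)$ defined by $F$.
\end{proof}

\begin{lemma}\label{lemma63}
Let $\Omega_p\subset Y_\x(\Q_p)$ be nonempty and open. Then $\P(g\Pi)$ meets $\Omega_p$ for all $g$ in some nonempty open subset of $G^\circ(\Q_p)$.
\end{lemma}

\begin{proof}
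Fix $\y\in\Omega_p$, and let $\y^\perp$ be its orthogonal complement with respect to $q$. The gradients of $q$ and $F$ on $U_\x$ are independent at $\y$. So $\z\mapsto\nabla F(\y)\cdot\z$ is a nonzero linear form on $\y^\perp/\Q_p\y$.

This quotient is a nondegenerate quadratic space of dimension $n-4\ge5$. It is therefore isotropic, and is spanned by its isotropic vectors. Hence there is a vector $\z\in\y^\perp$ with $q(\z)=0$ and $\nabla F(\y)\cdot\z\ne0$.

The form $q$ vanishes on the span of $\y$ and $\z$. By Witt's theorem, some isometry $g_0$ over $\Q_p$ satisfies $\y,\z\in g_0\Pi$. We may assume that $g_0\in G(\Q_p)$, after composing it if necessary with the reflection in an anisotropic vector orthogonal to $\y$ and $\z$.

Now $\y$ is a nonsingular zero of $F$ on $g_0\Pi$. By the implicit function theorem, $\P(g\Pi)$ meets $\Omega_p$ for all $g\in G(\Q_p)$ near $g_0$. This neighbourhood is Zariski dense in $G$, so it meets $G^\circ$.
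\end{proof}

\noindent\textit{Proof of Proposition \ref{proposition61}}. By Lemma \ref{lemma31}, the restriction of $F$ to $\Pi$ has a nontrivial zero over each $\Q_p$. Thus $Y_\x(\Q_p)\ne\emptyset$.

The Cayley parametrisation shows that $G$ is a rational variety over $\Q$, so it satisfies weak approximation. By Lemma \ref{lemma63}, there is a $g\in G^\circ(\Q)$ such that $\P(g\Pi)$ meets $\Omega_p$ for every $p\in S$. The restriction of $F$ to $g\Pi$ is a nonsingular rational cubic form in $10$ variables, and its zeros lie on $Y_\x$. An application of Lemma \ref{lemma33} finishes the proof. \qed

\section{Proof of Theorems \ref{theorem1} and \ref{theorem2}}

If there is a local obstruction at $p$, then every prime point lies on one of the hyperplanes $\psi_j=\pm p$. So the prime points are not Zariski dense. From now on we assume that there are no local obstructions.

In the cubic case, let $\Omega$ be the set of balanced points, which is nonempty by Lemma \ref{lemma61}. In the quadratic case, let $\Omega$ be as in Theorem \ref{theorem2}. For the statements about positive prime points, we keep only those points of $\Omega$ that have a representative at which every $\ell_j$ is positive. By hypothesis, this still leaves a nonempty open set.

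Let $P$ be a polynomial that does not vanish identically on $\widehat V$. We must find a prime point at which $P$ is nonzero. Some homogeneous component $P_0$ of $P$ does not vanish identically on $\widehat V$. Let $\Omega_\infty$ be the set of points of $\Omega$ that lie in $V^\circ$ and are not zeros of $P_0$. It is nonempty and open. Let $\x\in V(\Q)\cap\Omega_\infty$ be given by Proposition \ref{proposition51}.

We claim that $Y_\x$ has points over every $\Q_p$, and that its rational points approximate arbitrary local points at any finite set of primes. In the cubic case this is Proposition \ref{proposition61}. In the quadratic case, $Y_\x$ is defined by a nonsingular system of $R$ quadratic forms in $n-R-1\ge m$ variables, and it has a real point because $\x\in\Omega$. The claim then follows from Lemmas \ref{lemma31} and \ref{lemma32}.

Let $S$ be the set of primes at which $\x$ is not admissible. It is finite, by Lemmas \ref{lemma43}(ii) and \ref{lemma44}(i). For $p\in S$, let $\Omega_p$ be the set of $\y\in Y_\x(\Q_p)$ for which $\langle\x,\y\rangle$ is admissible. This set is open, and it is nonempty by the choice of $\x$.

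Choose one further prime $p^*\notin S$, and let $\Omega_{p^*}$ be the set of $\y\in Y_\x(\Q_{p^*})$ with
\begin{align}\label{indep}
\ell_i(\x)\ell_j(\y)-\ell_j(\x)\ell_i(\y)\ne0\qquad(1\le i<j\le k).
\end{align}
By Lemmas \ref{lemma42} and \ref{lemma43}, the variety $Y_\x$ is smooth and geometrically irreducible, and none of the linear forms in \eqref{indep} vanishes identically on it. So $\Omega_{p^*}$ is nonempty and open. By the claim, some $\y\in Y_\x(\Q)$ lies in $\Omega_p$ for all $p\in S\cup\{p^*\}$.

Let $E\subset\widehat V$ be the subspace spanned by $\x$ and $\y$. The line $\P(E)$ is admissible at $p\in S$ by the choice of $\y$, and at every other prime because it contains $\x$. The restrictions of the $\ell_j$ to $E$ are nonzero, and they are pairwise non-proportional by \eqref{indep}. Lemma \ref{lemma35} now shows that the prime points are Zariski dense in $E$. When every $\ell_j(\x)$ is positive, so are the positive prime points.

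Since $P_0(\x)\ne0$, the polynomial $P$ does not vanish identically on $E$. It is therefore nonzero at one of these points. This proves Theorems \ref{theorem1} and \ref{theorem2}, and with them Corollary \ref{cor1}.

It remains to deduce Corollary \ref{cor2}. For any $\x\in V(\R)$, the space $T_\x$ has codimension $2$. So every nontrivial real combination of $F_1$ and $F_2$ is indefinite on $T_\x$, and hence on $U_\x$. Two real quadratic forms in at least three variables with no definite combination have a nontrivial common zero \cite{Calabi}. Thus $\x$ lies on a real line contained in $V$, and Theorem \ref{theorem2} applies with $\Omega=V(\R)$ and $\psi_j(\x)=x_j$.

\end{document}
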